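# Finite images of smooth varieties have quotient singularities, and equidimensional representations are cofree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a normal complex variety that is the image of a smooth variety under a finite morphism has quotient singularities. This settles a conjecture recorded by Kollár. The result also holds in characteristic $p$ for morphisms of degree prime to $p$. Combining it with the slicing argument that Kaliman and Saveliev used for $\mathbb C_+$-quotients of threefolds, we prove Popov's conjecture: every equidimensional representation of a connected reductive group in characteristic zero is cofree.

## 1. Introduction

Throughout, $k$ is an algebraically closed field and varieties are irreducible. A variety $Y$ has a *quotient singularity* at a closed point $y$ if $(Y,y)$ is étale locally isomorphic to $(\mathbb A^n/\Gamma,0)$, where $\Gamma\subset GL_n(k)$ is a finite group of order invertible in $k$. Smooth points are included.

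Kaliman and Saveliev [KS] proved that the quotient of a smooth contractible affine threefold by a nontrivial $\mathbb C_+$-action is smooth. Their local argument [KS, Lemma 2.4, Proposition 2.5] runs as follows. The quotient map is equidimensional, so a smooth transversal slice is finite over the quotient. This forces a quotient singularity, whose group is then constrained by the total space.

The passage from "finitely covered by a smooth germ" to "quotient singularity" uses a theorem special to surfaces. We prove it in every dimension, and use it to settle two problems that [KS] does not consider.

### The problems and the best previous results

**Kollár's conjecture** ([Ko, §2.24], as formulated in [HM, §1.3]). *If $X\to Y$ is a finite surjective morphism of complex varieties, with $X$ smooth and $Y$ normal, then $Y$ has quotient singularities.*

For surfaces this follows from work of Brieskorn and Prill [Br, Pr]. In higher dimension, $Y$ was known to be $\mathbb Q$-factorial and a rational homology manifold (see [HM, §1.3]), and log terminal [Scho]. The difficulty is that the cover need not be Galois, even locally. There are stronger results in special settings:

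- Lazarsfeld [La] proved that a *smooth* projective image of $\mathbb P^n$ of positive dimension is $\mathbb P^n$.
- For bases of Lagrangian fibrations of compact hyperkähler manifolds, quotient singularities were established in 2026 as a step in OpenAI's proof that the base is $\mathbb P^n$. We rely here on Kim's account [Ki].
- Chen [Ch, Theorem 1.2] proved that $k[V]^G$ is polynomial if $G$ is a finite pseudoreflection group and $k[V]^H$ is polynomial for some subgroup $H$ of index invertible in $k$. There the cover is dominated by a smooth Galois cover, which is not available in general.

**Popov's conjecture**, also called the Russian conjecture. *Let $V$ be a representation of a connected reductive group $\mathbf G$ in characteristic zero. If $V\to V/\!/\mathbf G$ is equidimensional, then $k[V]^{\mathbf G}$ is a polynomial ring and $k[V]$ is free over it.*

Popov posed this in 1976 for semisimple groups [Po], and it was later extended to reductive groups. It was known for:

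- simple groups (Popov [Po], Schwarz [Schw], Adamovich);
- irreducible representations of semisimple groups (Littelmann [Li]);
- tori (Wehlau [W1]);
- products of two simple groups, with some exceptions (Wehlau [W2]).

The semisimple cases listed rest on classification. See [Pa, §4] for a recent account.

### New results

**Theorem 1.** *Let $f:X\to Y$ be a finite surjective morphism of varieties over $k$, with $X$ smooth and $Y$ normal. If $\deg f$ is invertible in $k$, then $Y$ has quotient singularities.*

This follows from a local statement.

**Theorem 2.** *Let $R\subset S=k[[x_1,\dots,x_n]]$ be a finite extension of complete Noetherian local $k$-algebras. Assume that $R$ is normal and that $d=[\operatorname{Frac}S:\operatorname{Frac}R]$ is invertible in $k$. Then there are a regular local ring $R'$ with $R\subset R'\subset S$ and a finite group $\Gamma$ of automorphisms of $R'$ such that $R=(R')^\Gamma$. The extension $R\subset R'$ is étale in codimension one, $|\Gamma|$ divides $d$, and $\Gamma$ acts linearly in suitable coordinates on $R'$.*

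**Theorem 3.** *Let $\operatorname{char}k=0$, and let $f:X\to Y$ be a dominant morphism of varieties with $Y$ normal. If $x$ is a smooth closed point of $X$ and $\dim_x f^{-1}(f(x))=\dim X-\dim Y$, then $Y$ has a quotient singularity at $f(x)$.*

**Theorem 4.** *Let $\operatorname{char}k=0$. Let $V$ be a representation of a connected linear algebraic group $\mathbf G$ such that $B=k[V]^{\mathbf G}$ is finitely generated. If the fibre of $V\to\operatorname{Spec}B$ through $0$ has dimension $\dim V-\dim B$, then $B$ is a polynomial ring and $k[V]$ is a free $B$-module. In particular, Popov's conjecture holds.*

We also obtain a version of Lazarsfeld's theorem for singular targets (Corollary 10).

The degree hypothesis in Theorem 2 cannot be dropped. In characteristic $2$, the singular subring $k[[x^2,xy,y^2]]\subset k[[x,y]]$ gives a purely inseparable extension, so no $R'$ as in the theorem exists.

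### Method

Chevalley's theorem on reflection groups [C] uses the fact that $1-\sigma$ is divisible by the equation of the mirror of a reflection $\sigma$. In our setting the reflections act on the Galois closure of the cover. This may be very singular, and the mirrors need not be Cartier divisors.

The main new point is that the division becomes possible *after taking the trace to $S$* (Lemma 7). Its proof borrows Roberts's idea [Ro] of using the cohomology complex of a resolution in place of a Cohen–Macaulay module. We then conclude by Serre's homological form of Chevalley's argument [Se], which is also used in [Ch].

### Results used

Besides standard commutative algebra [Ma] and Grothendieck duality, we use the following.

**Purity** [SGA1, Exp. X, §3]. Let $A$ be a complete regular local ring with algebraically closed residue field. If $U\subset\operatorname{Spec}A$ is open with complement of codimension at least two, then every finite étale cover of $U$ is trivial.

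**Resolution** [Hi]. Resolution of singularities and embedded resolution by projective birational morphisms hold for integral schemes of finite type over a complete Noetherian local $\mathbb Q$-algebra.

**Grauert–Riemenschneider vanishing**, in the form proved by Murayama [Mu]. Let $T$ be a complete Noetherian local domain containing $\mathbb Q$. Let $Z\to\operatorname{Spec}T$ be projective and birational, with $Z$ regular and integral. Let $\omega_Z$ be the canonical sheaf induced by a dualizing complex of $T$. Then $H^i(Z,\omega_Z)=0$ for $i>0$.

**Approximation** [Ar, Corollary 2.6]. Pointed $k$-varieties with $k$-isomorphic completed local rings have a common étale neighbourhood.

## 2. Reduction of Theorem 2 to a division identity

Keep the notation of Theorem 2. We may assume $n\ge1$. Put $\mathfrak m=(x_1,\dots,x_n)\subset S$.

Since $d$ is invertible in $k$, the extension of fraction fields is separable. Let $L$ be its Galois closure, and put
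$$G=\operatorname{Gal}(L/\operatorname{Frac}R),\qquad H=\operatorname{Gal}(L/\operatorname{Frac}S).$$
Let $T$ be the integral closure of $R$ in $L$. It is finite over $R$, so it is a complete normal local domain with residue field $k$. We have $T^G=R$ and $T^H=S$.

Call $\sigma\in G$ a *reflection* if $(1-\sigma)T\subset\mathfrak p$ for some height-one prime $\mathfrak p$ of $T$. Equivalently, $\sigma$ lies in the inertia group of $\mathfrak p$. The reflections generate a normal subgroup $N\subset G$.

Recall that inertia groups surject onto inertia groups in a Galois subextension, and that a Galois cover is étale where its inertia is trivial. Hence $T^{H\cap N}$ is étale over $S$ in codimension one. Since it is a domain, purity gives $T^{H\cap N}=S$. Thus $H\subset N$.

Put
$$R'=T^N\subset S,\qquad \Gamma=G/N.$$
Then $R=(R')^\Gamma$, and $R\subset R'$ is étale in codimension one for the same reason. Moreover $d=|\Gamma|\,[N:H]$. We can therefore define an $R'$-linear map
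$$e:S\to R',\qquad e(s)=\frac1{[N:H]}\sum_{gH\in N/H}g(s).$$

**Proposition 5.** *There are $R'$-linear maps $\partial_1,\dots,\partial_n:S\to S$ such that*
$$s=e(s)+\sum_{i=1}^n x_i\,\partial_i(s)\qquad\text{for all }s\in S.\tag{1}$$

We prove this in §3 in characteristic zero, and in §4 in positive characteristic.

**Lemma 6.** *Identity (1) implies that $R'$ is regular.*

*Proof.* The module $W=\operatorname{Tor}_1^{R'}(k,S)$ is finitely generated over $S$. Apply the additive functor $\operatorname{Tor}_1^{R'}(k,-)$ to (1), viewed as an identity between $R'$-linear endomorphisms of $S$. The map $e$ induces zero, because it factors through $R'$. Hence
$$w=\sum_i x_i\,(\partial_i)_*(w)\qquad\text{for all }w\in W.$$
So $W=\mathfrak mW$, and $W=0$ by Nakayama's lemma. The finite $R'$-module $S$ is therefore free. Regularity descends along flat local homomorphisms [Ma, Theorem 23.7]. ∎

*Proof of Theorem 2, given Proposition 5.* Only the linearity of the action remains. Since $|\Gamma|$ is invertible in $k$, the surjection $\mathfrak m_{R'}\to\mathfrak m_{R'}/\mathfrak m_{R'}^2$ has a $\Gamma$-equivariant $k$-linear section. A basis $y_1,\dots,y_n$ of its image gives $R'=k[[y_1,\dots,y_n]]$, with $\Gamma$ acting linearly. ∎

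## 3. The division identity in characteristic zero

**Lemma 7 (division of the trace).** *Let $\operatorname{char}k=0$. Let $T$ be a normal domain that is a finite extension of $S=k[[x_1,\dots,x_n]]$, and let $\operatorname{Tr}:T\to S$ be the field trace. For every height-one prime $\mathfrak p\subset T$ there are $S$-linear maps $\lambda_i:\mathfrak p\to S$ such that*
$$\operatorname{Tr}|_{\mathfrak p}=x_1\lambda_1+\dots+x_n\lambda_n.$$

The inclusion $\operatorname{Tr}(\mathfrak p)\subset\mathfrak m$ is elementary, and it would suffice if $\mathfrak p$ were free over $S$. We will embed $\mathfrak p$ in a free $S$-module to which the trace extends, still with values in $\mathfrak m$.

*Proof.* Choose a projective resolution $Z\to\operatorname{Spec}T$ on which the strict transform $D$ of $V(\mathfrak p)$ is regular. Let $Z_0\subset Z$ be the closed subscheme defined by $\mathfrak m\mathcal O_Z$. It is proper over $k$. It is connected by Zariski's connectedness theorem, because $H^0(Z,\mathcal O_Z)=T$ is local. It meets $D$, because $D$ is nonempty and proper over $S$.

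Consider the natural morphism
$$\iota:\ \mathcal Q=R\Gamma(Z,\mathcal O_Z(-D))\longrightarrow\mathcal P=R\Gamma(Z,\mathcal O_Z)$$
in the derived category of $S$. Both complexes are perfect, since $S$ is regular. On $H^0$, the morphism $\iota$ is the inclusion $\mathfrak p\subset T$.

**Step 1: $\mathcal Q$ has a minimal free model in nonnegative degrees.**

The morphism $Z\to\operatorname{Spec}S$ is projective and generically finite, and $Z$ is regular. Grothendieck duality gives
$$R\operatorname{Hom}_S(\mathcal Q,S)\simeq R\Gamma(Z,\omega_Z(D)).$$
We have the adjunction sequence
$$0\to\omega_Z\to\omega_Z(D)\to\omega_D\to0.$$
Grauert–Riemenschneider vanishing applies to both $Z\to\operatorname{Spec}T$ and $D\to\operatorname{Spec}T/\mathfrak p$. It follows that $H^i(Z,\omega_Z(D))=0$ for $i>0$.

Thus $R\operatorname{Hom}_S(\mathcal Q,S)$ is a finite $S$-module placed in degree zero. Dualizing its minimal free resolution gives
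$$\mathcal Q\simeq(E^0\to E^1\to\cdots\to E^n),$$
where the $E^j$ are finite free and the differentials vanish modulo $\mathfrak m$. In particular,
$$\mathfrak p=\ker(E^0\to E^1),\qquad H^0(\mathcal Q\otimes^L_Sk)=E^0/\mathfrak mE^0.\tag{2}$$

**Step 2: the trace extends to a morphism $t:\mathcal P\to S$.**

Represent $\mathcal P$ by a bounded complex $F$ of finite free $S$-modules. Represent the cup product $\mathcal P\otimes_S^L\mathcal P\to\mathcal P$ by a chain map $\mu:F\otimes_SF\to F$. For $a\in F^0$, set
$$t(a)=\sum_j(-1)^j\operatorname{tr}\big(\mu(a\otimes-):F^j\to F^j\big).$$
If $a$ is a coboundary, then $\mu(a\otimes-)$ is null-homotopic, so $t(a)=0$. Hence $t$ is a chain map $F\to S$.

Let $S\to\kappa$ be a homomorphism to a field. The alternating trace of an endomorphism of a finite complex of finite-dimensional vector spaces can be computed on cohomology. So, for $a\in H^0(\mathcal P\otimes_S^L\kappa)$,
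$$(t\otimes\kappa)(a)=\sum_j(-1)^j\operatorname{tr}\big(\text{multiplication by }a\text{ on }H^j(\mathcal P\otimes_S^L\kappa)\big).\tag{3}$$

For $\kappa=\operatorname{Frac}S$, the cohomology is $\operatorname{Frac}T$ in degree zero. Hence $H^0(t):T\to S$ is $\operatorname{Tr}$.

For $\kappa=k$, formula (3) shows that $t\otimes k$ kills every nilpotent element of the ring $H^0(\mathcal P\otimes_S^Lk)$.

**Step 3: the image of $H^0(\mathcal Q\otimes_S^Lk)$ in $H^0(\mathcal P\otimes_S^Lk)$ consists of nilpotent elements.**

Let $C$ be the ordered Čech complex of $\mathcal O_Z$ for a finite affine cover. It is a differential graded $S$-algebra under cup product. Let $C(-D)\subset C$ be the Čech complex of $\mathcal O_Z(-D)$. Let $K$ be the Koszul algebra of $x_1,\dots,x_n$ over $S$, with $K_i$ in cohomological degree $-i$.

Since $K$ is a free differential graded algebra resolution of $k$, the algebra $C\otimes_SK$ computes $H^*(\mathcal P\otimes_S^Lk)$ together with its product. The subcomplex $C(-D)\otimes_SK$ computes $\mathcal Q\otimes_S^Lk$. So a class in the image is represented by a cocycle
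$$a=a_0+\dots+a_n,\qquad a_j\in C^j(-D)\otimes_S K_j.$$

The complex $C/\mathfrak mC$ is the Čech complex of $\mathcal O_{Z_0}$. The algebra map $C\otimes K\to C/\mathfrak mC$ sends $a$ to a function
$$\bar a_0\in H^0(Z_0,\mathcal O_{Z_0}).$$
This ring is Artinian and local, because $Z_0$ is proper and connected. The function $\bar a_0$ vanishes on the nonempty set $D\cap Z_0$, so it is nilpotent.

Consequently, some power $b=a^r$ has its component in $C^0\otimes K_0$ lying in $\mathfrak mC^0$. Subtracting the coboundary of a suitable element of $C^0\otimes K_1$ removes this component. The class of $b$ is then represented by an element of the ideal $C\otimes K_{\ge1}$. The $(n+1)$-st power of this ideal is zero, so the class of $a$ is nilpotent.

**Step 4: conclusion.**

The composite $t\circ\iota:\mathcal Q\to S$ is represented by an $S$-linear map $\lambda:E^0\to S$. By Step 2 and (2), $\lambda|_{\mathfrak p}=\operatorname{Tr}|_{\mathfrak p}$.

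By Steps 2 and 3, $\lambda\otimes k$ vanishes on $H^0(\mathcal Q\otimes_S^Lk)=E^0/\mathfrak mE^0$. Thus $\lambda(E^0)\subset\mathfrak m$. Since $E^0$ is free, we can write $\lambda=\sum_i x_i\lambda_i$ with $S$-linear maps $\lambda_i:E^0\to S$. Restricting them to $\mathfrak p$ proves the lemma. ∎

*Proof of Proposition 5 in characteristic zero.* Put $\tau=|H|^{-1}\operatorname{Tr}:T\to S$, so that $\tau|_S=\mathrm{id}_S$. Let
$$J=\mathfrak m\cdot\operatorname{Hom}_{R'}(T,S),$$
where $S$ acts through the target.

Let $\sigma$ be a reflection, with $(1-\sigma)T\subset\mathfrak p$, and let $g\in N$. The map $(1-\sigma)g:T\to\mathfrak p$ is $R'$-linear. Lemma 7 gives
$$\tau g-\tau\sigma g=|H|^{-1}\sum_i x_i\,\big(\lambda_i\circ(1-\sigma)g\big)\in J.$$
Every element of $N$ is a product of reflections. By induction on the length of the product, $\tau-\tau g\in J$ for all $g\in N$.

Restrict to $S$ and average over representatives of $N/H$. Since $\tau|_S=\mathrm{id}_S$ and $\tau e=e$, we obtain
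$$\mathrm{id}_S-e\in\mathfrak m\cdot\operatorname{Hom}_{R'}(S,S).$$
This is (1). ∎

## 4. The division identity in characteristic $p$

Here Frobenius replaces resolution and vanishing. This section is not needed for the results in characteristic zero.

*Proof of Proposition 5 in characteristic $p>0$.* Regard the ring $M=S\otimes_{R'}S$ as a finite $S$-module through its first factor. Write $(-)^*=\operatorname{Hom}_S(-,S)$. Define $\lambda\in M^*$ by
$$\lambda(a\otimes b)=a\,(b-e(b)).$$
Under the identification $M^*=\operatorname{Hom}_{R'}(S,S)$, identity (1) says that $\lambda\in\mathfrak mM^*$.

Since $[N:H]^{-1}\in\mathbb F_p$, we have $e(b^p)=e(b)^p$. Hence
$$\lambda(z^p)=\lambda(z)^p\qquad\text{for all }z\in M.\tag{4}$$

**Step 1: $\beta(\lambda)\in\mathfrak m$ for every $\beta\in M^{**}$.**

The ring $T$ and its height-one primes are reflexive $S$-modules, because $T$ is a normal domain finite over $S$. An $S$-linear map from $M$ to a reflexive module extends uniquely to $M^{**}$.

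For $g\in N$, let $\varphi_g:M^{**}\to T$ be the extension of $a\otimes b\mapsto a\,g(b)$. Let $\sigma$ be a reflection with $(1-\sigma)T\subset\mathfrak p$. Then $\varphi_g-\varphi_{\sigma g}$ maps $M$ into $\mathfrak p$. Since $\mathfrak p$ is reflexive, it also maps $M^{**}$ into $\mathfrak p\subset\mathfrak m_T$.

It follows that all the $\varphi_g$ agree modulo $\mathfrak m_T$. Therefore
$$\beta(\lambda)=\varphi_1(\beta)-\frac1{[N:H]}\sum_{gH\in N/H}\varphi_g(\beta)\in\mathfrak m_T\cap S=\mathfrak m.$$

**Step 2: for some power $q$ of $p$ there are $\nu_i\in M^*$ with**
$$(x_1\cdots x_n)^{q-1}\lambda=\sum_i x_i^q\,\nu_i.\tag{5}$$

The injective hull of $k$ over $S$ is
$$I=\varinjlim_j S/(x_1^j,\dots,x_n^j),$$
with transition maps given by multiplication by $x_1\cdots x_n$. Its socle generator $u$ is represented at stage $j$ by $(x_1\cdots x_n)^{j-1}$.

Since $S$ is complete, $\operatorname{Hom}_S(I,I)=S$. Hence $\operatorname{Hom}_S(M^*\otimes_S I,I)=M^{**}$. The map corresponding to $\beta\in M^{**}$ sends $\lambda\otimes u$ to $\beta(\lambda)u$, which is zero by Step 1.

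As $I$ is an injective cogenerator, $\lambda\otimes u=0$. This element then vanishes at all sufficiently late stages of the direct limit, which gives (5).

**Step 3: taking $q$-th roots.**

Every $s\in S$ has a unique expression
$$s=\sum_{\alpha\in\{0,\dots,q-1\}^n}s_\alpha^q\,x^\alpha,\qquad s_\alpha\in S.$$
Put $\Phi(s)=s_{(q-1,\dots,q-1)}$. The map $\Phi$ is additive and satisfies $\Phi(a^qs)=a\Phi(s)$.

Evaluate (5) at $z^q$ for $z\in M$, use (4), and apply $\Phi$. The result is
$$\lambda(z)=\sum_i x_i\,\Phi\big(\nu_i(z^q)\big).$$
Each map $z\mapsto\Phi(\nu_i(z^q))$ is $S$-linear. Thus $\lambda\in\mathfrak mM^*$. ∎

Theorem 2 is now proved in all characteristics.

## 5. Finite and equidimensional morphisms

*Proof of Theorem 1.* Let $y\in Y$ be a closed point. The ring $R=\widehat{\mathcal O}_{Y,y}$ is a normal domain, and
$$(f_*\mathcal O_X)_y\otimes_{\mathcal O_{Y,y}} R=\prod_{f(x)=y}\widehat{\mathcal O}_{X,x}.$$
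Each factor is a power series ring that is a finite extension of $R$. Their degrees over $R$ add up to $\deg f$, so at least one of these degrees is invertible in $k$. Theorem 2 gives $R\cong k[[y_1,\dots,y_n]]^\Gamma$, with $\Gamma$ acting linearly and of order invertible in $k$. Approximation finishes the proof. ∎

The next proposition uses the slicing argument of [KS]. After slicing, we lift the entire source germ to the smooth chart of the quotient singularity.

**Proposition 8.** *Let $\operatorname{char}k=0$. Let $R\to A$ be a local homomorphism of complete Noetherian local $k$-algebras with residue field $k$. Assume that $R$ is normal of dimension $n$, that $A$ is regular of dimension $n+c$, and that $\dim A/\mathfrak m_RA=c$.*

*Then $R=(R')^\Gamma$ for a power series ring $R'$ in $n$ variables and a finite group $\Gamma$ acting linearly. Moreover, $R\to A$ extends to a faithfully flat local homomorphism $R'\to A$.*

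*Proof.* Choose $c$ general linear forms $z_1,\dots,z_c$ in a regular system of parameters of $A$. They form a system of parameters of $A/\mathfrak m_RA$, and $S=A/(z_1,\dots,z_c)$ is regular of dimension $n$.

The module $S/\mathfrak m_RS$ has finite length, so $S$ is finite over $R$ by completeness [Ma, Theorem 8.4]. Since $R$ is a domain of the same dimension as $S$, the map $R\to S$ is injective. Theorem 2 now provides $R'$ and $\Gamma$.

Let $V(\mathfrak a)\subset\operatorname{Spec}R$ be the locus over which $R'$ is not étale. It has codimension at least two. If it is nonempty, then [Ma, Theorem 15.1] gives
$$\dim A/\mathfrak aA\le\dim R/\mathfrak a+c\le\dim A-2.$$
Put $U=\operatorname{Spec}A\setminus V(\mathfrak aA)$. By purity, the finite étale cover $U\times_{\operatorname{Spec}R}\operatorname{Spec}R'\to U$ has a section. This gives an $R$-algebra homomorphism
$$R'\to H^0(U,\mathcal O_U)=A.$$

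Since $\mathfrak m_{R'}$ is the radical of $\mathfrak m_RR'$, this homomorphism is local and its closed fibre has dimension $c$. Both rings are regular, so it is flat [Ma, Theorem 23.1], and hence faithfully flat. ∎

*Proof of Theorem 3.* Apply Proposition 8 to $\widehat{\mathcal O}_{Y,f(x)}\to\widehat{\mathcal O}_{X,x}$, and then use approximation. ∎

## 6. Graded rings and Popov's conjecture

In this section $\operatorname{char}k=0$.

**Theorem 9.** *Let $P$ be a polynomial ring over $k$ in finitely many variables of positive degree. Let $B\subset P$ be a normal, finitely generated graded subalgebra such that*
$$\dim P/B_+P=\dim P-\dim B.$$
*Then there is a graded polynomial subalgebra $B'$ with $B\subset B'\subset P$ such that $P$ is free over $B'$ and $B=(B')^\Gamma$ for a finite group $\Gamma$ of graded automorphisms of $B'$.*

*In particular, if $B$ is integrally closed in $P$, then $B$ is a polynomial ring and $P$ is free over $B$.*

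*Proof.* Apply Proposition 8 to the completions
$$R=\prod_jB_j\ \subset\ A=\prod_jP_j.$$
A faithfully flat map is injective, so we may write $R\subset R'\subset A$. We show that $R'$ and $\Gamma$ respect the grading.

*The Euler derivation preserves $R'$.* Define $\theta:A\to A$ by $\theta(\sum a_j)=\sum ja_j$, where $a_j\in P_j$. It preserves $R$. Let $a\in R'$. Differentiating the minimal equation of $a$ over $\operatorname{Frac}R$, which is separable, shows that $\theta(a)\in\operatorname{Frac}R'$. Faithful flatness gives $A\cap\operatorname{Frac}R'=R'$. Hence $\theta(a)\in R'$.

*The ring $R'$ contains the homogeneous components of its elements.* Put $A_{\ge m}=\prod_{j\ge m}P_j$. The ideals $R'\cap A_{\ge m}$ contain $\mathfrak m_{R'}^m$ and have zero intersection. By Chevalley's lemma on complete local rings, they define the $\mathfrak m_{R'}$-adic topology. Therefore $R'$ is closed in $A$.

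Let $a=\sum a_j\in R'$ and fix $j$. For each $m>j$, choose a polynomial $h\in \mathbb Q[t]$ with $h(j)=1$ and $h(i)=0$ for all other $i\in\{0,\dots,m-1\}$. Then $h(\theta)a\in R'$, and $h(\theta)a\equiv a_j$ modulo $A_{\ge m}$. Letting $m\to\infty$ gives $a_j\in R'$.

*Construction of $B'$.* It follows that $B'=R'\cap P$ is graded and dense in $R'$. We can therefore choose a regular system of parameters $y_1,\dots,y_n$ of $R'$ consisting of homogeneous elements of $B'$ of positive degree. Then $R'=k[[y_1,\dots,y_n]]$, and comparing degrees gives $B'=k[y_1,\dots,y_n]$.

By flatness, the $y_i$ form a regular sequence in $A$. Being homogeneous, they form a regular sequence in $P$. So $P$ is free over $B'$.

*The group action.* For $\gamma\in\Gamma$, the derivations $\theta$ and $\gamma\theta\gamma^{-1}$ of $R'$ agree on $R$. They are equal, because the extension of fraction fields is separable algebraic. Hence $\Gamma$ preserves each eigenspace $B'_j=\ker(\theta-j:R'\to R')$. Finally,
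$$(B')^\Gamma=R\cap P=B.$$

The last assertion of the theorem follows because $B'$ is integral over $B$. ∎

*Proof of Theorem 4.* The ring $B=k[V]\cap k(V)^{\mathbf G}$ is normal and graded. The hypothesis on the fibre through $0$ is the dimension hypothesis of Theorem 9 for $P=k[V]$.

Suppose that $a\in k[V]$ is integral over $B$. All its $\mathbf G$-translates are roots of the same monic polynomial over $B$, so its orbit is finite. Since $\mathbf G$ is connected, $a$ is invariant. Thus $B$ is integrally closed in $k[V]$, and Theorem 9 applies.

For reductive $\mathbf G$, finite generation of $B$ is Hilbert's theorem. This proves Popov's conjecture. ∎

**Corollary 10.** *Let $f:\mathbb P^n\to Y$ be a surjective morphism onto a normal projective variety of positive dimension, in characteristic zero. Then $Y$ is the quotient of a weighted projective space $\mathbb P(w_0,\dots,w_n)$ by a finite group.*

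*Proof.* Let $\mathcal L$ be an ample line bundle on $Y$. Then $f^*\mathcal L\cong\mathcal O(r)$ for some $r>0$, and $f$ is finite. Pullback embeds the normal ring $B=\bigoplus_{m\ge0}H^0(Y,\mathcal L^m)$ in $P=k[x_0,\dots,x_n]$, with its $m$-th summand in degree $mr$.

We have $\dim B=n+1$. Also $\dim P/B_+P=0$, since a power of $\mathcal L$ is base-point free. Theorem 9 gives
$$Y=\operatorname{Proj}B=(\operatorname{Proj}B')/\Gamma,$$
where $B'$ is a positively graded polynomial ring in $n+1$ variables. ∎
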